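\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\numberwithin{thm}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\td}{\mathtt d}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Universality of the FK-Ising Model on Space-Like Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

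\begin{document}

\begin{abstract}
We prove that the loop ensemble of the FK-Ising model has a scaling limit on s-embeddings approximating an arbitrary uniformly space-like Lipschitz surface in the Minkowski space $\R^{2,1}$. The limit depends only on the surface, is H\"older continuous in it, and is reached at a polynomial rate. The surface need not be maximal or smooth, and the only local assumption is that the tiles are not stretched-exponentially thin. We also obtain limits of crossing events in bounded domains. The proof replaces one lattice by another, one mesoscopic box at a time. Discrete complex analysis shows that a replacement is invisible unless six arms leave the box, and crossing estimates show that such boxes are rare.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{FK-Ising model}, the random cluster representation of the planar Ising model \cite{grimmett}, is among the best understood critical percolation models. Smirnov's fermionic observable \cite{smirnov} led to the convergence of its interface to $\mathrm{SLE}_{16/3}$ on the square lattice and on isoradial graphs \cite{chelkak-smirnov,sle-convergence}, and then to the convergence of all of its loops \cite{ks-loops}.

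Chelkak's \emph{s-embeddings} \cite{chelkak} extend the underlying discrete complex analysis to general weighted planar graphs, by drawing the graph as a discrete surface in the Minkowski space $\R^{2,1}$. The guiding prediction is that the limit of this surface is all that the model remembers about the lattice. Uniformly space-like surfaces should correspond to critical and near-critical models, with the mean curvature playing the role of the mass.

Several parts of this picture are known. For general uniformly space-like surfaces, Mahfouf proved crossing estimates \cite{mahfouf}, which give subsequential limits of the loops, and the convergence of full-plane fermion and energy correlations \cite{mahfouf-qc}. The law of the curves has been identified for special surfaces. Under a bounded geometry assumption, the interface converges to $\mathrm{SLE}_{16/3}$ if the surface is flat \cite{chelkak} or, by Park's theorem \cite{park}, maximal. Chelkak and Wei \cite{chelkak-wei} proved the strong crossing estimates needed to extend this to loops. For a constant mass on isoradial graphs, the observable converges by \cite{park-massive}, and the recent preprint \cite{openai} gives the convergence of the interface to a massive SLE.

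Here we prove the prediction for the full-plane loop ensemble and \emph{every} uniformly space-like Lipschitz surface. This is the natural class, since all limits of the embeddings in \cite{mahfouf} belong to it. The mass is then only a distribution, and it need not become negligible on small scales. For instance, a surface with a crease describes the square lattice with a defect line.

In this generality we know of no continuum candidate, such as an SLE with drift, that a martingale observable could identify. We therefore compare two discrete models directly. Our main tool is an approximate, macroscopic analogue of the star-triangle relation: two pieces of lattice which approximate the same piece of surface induce almost the same law of boundary connections.

\subsection{FK-Ising loops on s-embeddings}\label{subsec:results}
Write $\|(z,t)\|^2=|z|^2-t^2$ on $\C\times\R\cong\R^{2,1}$. An \emph{s-embedding} $\cS$ is a locally finite edge-to-edge tiling of $\C$ by simple, possibly non-convex, quadrilaterals $e=(v_0^\bullet v_0^\circ v_1^\bullet v_1^\circ)$, called \emph{quads}, whose vertices are alternately primal and dual. It comes with a real function $\cQ$ on vertices such that
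\[
\cQ(v^\bullet)-\cQ(v^\circ)=|\cS(v^\bullet)-\cS(v^\circ)|\quad\text{for each side }(v^\bullet v^\circ),
\]
where $\cS(v)$ is the position of $v$. Thus each quad has an inscribed circle, whose radius we call $r_e$. We assume that dual vertices have degree at least three.

Each quad carries a primal edge $(v_0^\bullet v_1^\bullet)$ and a dual edge $(v_0^\circ v_1^\circ)$, drawn through the centre of this circle. Let $\ell_e^\bullet,\ell_e^\circ$ be the Minkowski distances between their endpoints under $(\cS,\cQ)$, and set
\[
\tan\theta_e=\ell_e^\bullet/\ell_e^\circ,\qquad x_e=\tan(\theta_e/2).
\]
These are the usual weights of an s-embedding (see \cite[Section 2.1]{chelkak-wei}). On a finite piece of $\cS$, the FK-Ising model gives a set $\omega$ of \emph{open} primal edges a probability proportional to
\[
2^{\#\operatorname{clusters}(\omega)}\prod_{e\in\omega}\frac{1-x_e}{x_e}.
\]
The duals of the other edges are \emph{dual-open}. Primal and dual clusters are separated by disjoint simple \emph{loops}, which cross each side once, with its primal end on their left.

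Fix $\kappa<1$, and let $\vartheta:\C\to\R$ be $\kappa$-Lipschitz. We call $\cS$ a \emph{$\delta$-approximation} of $\vartheta$ if it satisfies the following two conditions:
\begin{itemize}
\item $\operatorname{Approx}(\vartheta,\delta)$: $|\cQ(v)-\vartheta(\cS(v))|\le\delta$ for every vertex $v$;
\item $\operatorname{FAT}(\delta)$: $r_e\ge\exp(-\delta^{-1/2})$ for every quad $e$.
\end{itemize}
Angles, degrees and ratios of lengths are otherwise unrestricted. For small $\delta$ there is a unique infinite-volume FK-Ising measure on $\cS$, and all of its loops are finite (Section \ref{subsec:arms}).

We equip closed curves in the Riemann sphere with the uniform spherical distance up to reparametrisation. The \emph{loop ensemble} is the compact set consisting of all loops and all constant curves, and we compare such sets in the Hausdorff distance, as in \cite{aizenman-burchard}. Let $\P_\cS$ be the law of the loop ensemble on $\cS$, and let $d$ be the Prokhorov distance between laws, which is complete. Our main result is the following.

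\begin{thm}\label{thm:main}
For each $\kappa<1$ there are $C,\gamma,\delta_0>0$, and for each $\kappa$-Lipschitz $\vartheta:\C\to\R$ there is a law $\P_\vartheta$, such that the following hold for all $\delta\le\delta_0$.
\begin{enumerate}
\item There exist $\delta$-approximations of $\vartheta$, and every such $\cS$ satisfies $d(\P_\cS,\P_\vartheta)\le C\delta^\gamma$.
\item If $\vartheta'$ is $\kappa$-Lipschitz and $|\vartheta-\vartheta'|\le\delta$ on $B(0,1/\delta)$, then $d(\P_\vartheta,\P_{\vartheta'})\le C\delta^\gamma$.
\end{enumerate}
\end{thm}

The second part removes the need for any rate of convergence of the surfaces. Recall that $\operatorname{Lip}(\kappa,\delta)$ means that $|\cQ(v)-\cQ(v')|\le\kappa|\cS(v)-\cS(v')|$ whenever $|\cS(v)-\cS(v')|\ge\delta$.

\begin{corollary}\label{cor:no-rate}
Suppose that s-embeddings $(\cS^\delta,\cQ^\delta)$ satisfy $\operatorname{Lip}(\kappa,\delta)$ and $\operatorname{FAT}(\delta)$, and that $\cQ^\delta\to\vartheta$ locally uniformly as $\delta\downarrow0$. Then $\P_{\cS^\delta}\to\P_\vartheta$.
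\end{corollary}

Up to multiplying $\delta$ by a constant, the first two hypotheses follow from the condition $\operatorname{UNIF}(\delta)$ of \cite{chelkak,park}. The next corollary gives explicit examples with rough surfaces. Write $x_e=e^{-2J_e}$ and $J_c=\frac12\log(1+\sqrt2)$.

\begin{corollary}\label{cor:layered}
Fix $M>0$. Let $\varphi^\delta:\R\to[-M,M]$ take a constant value $\varphi_k$ on each interval $(k\delta,(k+1)\delta)$, and converge almost everywhere to $\varphi$. Give the vertical edges of $\delta\Z^2$ the coupling $J_c$, and the horizontal edges at height $k\delta$ the coupling $J_k=J_c+\frac14(\varphi_{k-1}-\varphi_k)$, assumed to be at least $1/M$. Then the loop ensembles converge in law to a limit depending only on $\varphi$.
\end{corollary}

A step function gives the critical model with a defect line of arbitrary positive coupling. If instead $(J_k-J_c)/\sqrt\delta$ are bounded centred i.i.d.\ variables for $|k|\le1/\delta$, and vanish otherwise, then by Skorokhod's representation the quenched law converges in distribution, with $\varphi$ a Brownian path.

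Boundary conditions are treated by monotonicity. Let $\Omega^\bullet\subset\Omega$ be bounded open sets. For $t\in\R$, put $\Omega_t=\{z:\dist(z,\Omega^c)-\dist(z,\Omega)>t\}$, and define $\Omega_t^\bullet$ likewise. Let $\P_\cS^t$ be the FK-Ising measure in which the edges of quads contained in $\Omega_t^\bullet$ are fixed to be open, and those of quads not contained in $\Omega_t$ are fixed to be closed. This covers free boundary conditions ($\Omega^\bullet=\emptyset$), and wired or Dobrushin ones ($\Omega^\bullet$ a collar of the wired arc). In the spirit of \cite{aizenman-burchard,schramm-smirnov}, we record all crossings by the random function of a curve $\Gamma$
\[
\chi(\Gamma)=\max\{0,\,1-\dist(\Gamma,\{\text{open paths and constant curves}\})\},
\]
where the distance is the uniform Euclidean one up to reparametrisation.

\begin{thm}\label{thm:domains}
Let $\cS^\delta$ be $\delta$-approximations of a $\kappa$-Lipschitz $\vartheta$, and let $t_\delta\to t$. Assume either that $t_\delta\ge t+\delta^\gamma$, or that $t$ avoids a countable set determined by $(\vartheta,\Omega,\Omega^\bullet)$. Then the finite-dimensional distributions of $\chi$ under $\P^{t_\delta}_{\cS^\delta}$ converge, and the limit depends only on $(\vartheta,\Omega,\Omega^\bullet,t)$.
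\end{thm}

Thus arbitrarily rough sets are allowed if they are discretised slightly from the inside. This statement concerns crossings: we do not prove convergence of the Dobrushin interface as a curve.

\subsection{Lattice replacement framework}\label{subsec:framework}
From now on $\delta$ is small, $\tau=\exp(-\delta^{-1/2})$, and positive constants $c,C$ depend only on $\kappa$ unless stated otherwise. An s-embedding is \emph{admissible} for $\vartheta$ if $|\cQ-\vartheta\circ\cS|\le C_0\delta$ and all $r_e\ge\tau^{100}$, with $C_0=C_0(\kappa)$ given by the next proposition. Its quads have diameter $O(\delta)$, because their sides are light-like. We first need lattices which interpolate between two given ones.

\begin{proposition}\label{prop:hybrid}
Let $\cS,\cS'$ be $\delta$-approximations of $\kappa$-Lipschitz functions $\vartheta,\vartheta'$, and suppose that $|\vartheta-\vartheta'|\le\delta$ on a set $K\subset\delta\Z^2$. There are s-embeddings $\cS_A,\cS'_A$, indexed by $A\subset K$ and admissible for $\vartheta,\vartheta'$ respectively, such that:
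\begin{enumerate}
\item $\cS_\emptyset=\cS$ and $\cS'_\emptyset=\cS'$;
\item the quads of $\cS_A$, or of $\cS_A'$, containing a point $z$ depend on $A$ only through $A\cap B(z,C_0\delta)$;
\item $\cS_K$ and $\cS'_K$ have the same quads at $z$ if $\delta\Z^2\cap B(z,C_0\delta)\subset K$.
\end{enumerate}
Moreover, every $\kappa$-Lipschitz $\vartheta$ has an admissible s-embedding with all $r_e\ge\delta^{200}$.
\end{proposition}

A \emph{discrete domain} $D$ is a union of quads bounded by a simple cycle of sides. Each disc is contained in a discrete domain that lies within $O(\delta)$ of it. The arcs of loops inside $D$ pair up the sides on $\partial D$, and we call this pairing the \emph{link pattern} $\pi_D$. By a \emph{measure around $D$} we mean the FK-Ising measure on a larger discrete domain with free boundary conditions, where any edges outside $D$ may be fixed to be open or closed.

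\begin{thm}\label{thm:replacement}
There are $a,a'>0$, depending only on $\kappa$, with the following property. Let $\delta^a\le\eta\le1$, and let $A\subset A'\subset K$ differ only in $B(u,\eta)$. Fix a discrete domain $D\supset B(u,20\eta)$ and a measure around $D$. Then the laws of the pair
\[
(\text{configuration outside }D,\ \pi_D)
\]
on $\cS_A$ and on $\cS_{A'}$ are at total variation distance at most $C\delta^{a'}$.
\end{thm}

When these pairs agree, the loops agree up to the diameter of $D$. Theorem \ref{thm:main} follows by applying this in many small domains.

The analytic input concerns partition functions. For a non-crossing pairing $\xi$ of the sides on $\partial D$, drawn outside $D$, set
\[
Z_D(\xi)=\sum_{\omega\text{ in }D}\sqrt2^{\,\#\operatorname{loops}(\omega,\xi)}\prod_{e\in\omega}\frac{1-x_e}{\sqrt2}\prod_{e\notin\omega}x_e .
\]
By Euler's formula, the summands are proportional to the FK-Ising probabilities in $D$, given an exterior configuration which induces $\xi$.

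\begin{proposition}\label{prop:partition}
There are $C_1,\alpha>0$, depending only on $\kappa$, with the following property. Suppose that two s-embeddings, admissible for the same $\vartheta$, differ only in quads contained in $B(u,r)$, where $\delta^{1/4}\le r\le1$. Then their partition functions in any discrete domain $D\supset B(u,C_1r)$ satisfy
\[
\frac{Z'_D(\xi)}{Z_D(\xi)}=(1+O(\delta^\alpha))\,\frac{Z'_D(\zeta)}{Z_D(\zeta)},
\]
uniformly over non-crossing pairings $\xi,\zeta$.
\end{proposition}

Consequently, replacing one small box hardly changes the law of the configuration away from it. If four long arcs reach the box, the probabilities of their two possible connections are also functions of ratios of partition functions. What remains is the event that six arcs reach the box.

\begin{remark}
Transforming one lattice into another is the strategy of the star-triangle proofs of universality \cite{grimmett-manolescu,dkkmo}, in which each move is exact. Our box-by-box comparison is a form of Lindeberg's method, combined with Russo's formula. The absence of six-arm points is a familiar principle \cite{cdh,kemppainen-smirnov}. We need a version for their expected number, without translation invariance, and prove it below. Proposition \ref{prop:hybrid} extends the constructions from circle patterns and triangulations in \cite{lis} and \cite[Remark 1.3]{park}. A different way of welding s-embeddings appears in \cite{mahfouf}.
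\end{remark}

\subsection{Outline of the paper}
Section \ref{subsec:geometry} identifies s-embeddings with weighted Voronoi diagrams and proves Proposition \ref{prop:hybrid}. Section \ref{subsec:fermions} collects the facts about discrete fermions that are used in Section \ref{subsec:partition} to prove Proposition \ref{prop:partition}. Section \ref{subsec:arms} counts six-arm points. The remaining subsections prove Theorems \ref{thm:replacement}, \ref{thm:main} and \ref{thm:domains}, in this order.

\section{Stability of the Partition Functions}

\subsection{Lorentz geometry and hybrid embeddings}\label{subsec:geometry}
For each side $c=(v^\bullet v^\circ)$, choose a square root $\cX(c)$ of $\cS(v^\bullet)-\cS(v^\circ)$. In a quad $e$, write $\cX_{pq}=\cX((v_p^\bullet v_q^\circ))$. The pairs $(\cX_{00},\cX_{11})$ and $(\cX_{01},\cX_{10})$ have the same sum of squares and the same sum of squared moduli. Hence, up to signs,
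\[
\cX_{01}=\cX_{00}\sin\theta+\cX_{11}\cos\theta,\qquad \cX_{10}=\cX_{00}\cos\theta-\cX_{11}\sin\theta
\]
for some $\theta\in(0,\frac\pi2)$. Put $\Delta_e=|\Im(\overline{\cX_{00}}\cX_{11})|$. The identity $|a^2-b^2|^2-(|a|^2-|b|^2)^2=4(\Im\bar ab)^2$ gives $\ell_e^\bullet=2\Delta_e\sin\theta$ and $\ell_e^\circ=2\Delta_e\cos\theta$, so $\theta=\theta_e$. Dividing the area by the half-perimeter, we get
\begin{equation}\label{eq:inradius}
r_e=\Delta_e\sin\theta_e\cos\theta_e,\qquad (2r_e)^{-2}=(\ell_e^\bullet)^{-2}+(\ell_e^\circ)^{-2}.
\end{equation}

A \emph{site} is a point $v=(s_v,t_v)\in\C\times\R$. Its past light cone is the graph of $k_v(z)=t_v-|z-s_v|$. Let $\cV$ be a locally finite set of sites with $t_v=\vartheta(s_v)+O(\delta)$, whose positions $s_v$ are $O(\delta)$-dense. Put
\[
q=\max_{v\in\cV}k_v=\vartheta+O(\delta).
\]
Call $v$ \emph{hidden} if $k_w(s_v)\ge t_v$ for another site $w$. In that case $k_v\le k_w$, so discarding hidden sites does not change $q$. The remaining, \emph{visible}, sites are pairwise space-like separated. The \emph{cell} of a visible site $v$ is $\{k_v=q\}$. Since $\kappa<1$, cells have diameter $O(\delta)$, and a site can only be hidden from distance $O(\delta)$. The cells form the classical additively weighted Voronoi diagram \cite{aurenhammer}.

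\begin{lemma}\label{lem:voronoi}
Take the visible sites as primal vertices, and the points lying in at least three cells as dual vertices. Join each dual vertex to the sites of the cells that contain it, and let $\cQ=q\circ\cS$. This is an s-embedding, which we call the \emph{diagram} of $\cV$. Conversely, an admissible s-embedding is the diagram of its primal vertices.
\end{lemma}

\begin{proof}
Let $w-v=(b,h)$ be space-like, $|n|=1$ and $\rho>0$. Squaring shows that
\begin{equation}\label{eq:polar}
k_v(s_v+\rho n)\ge k_w(s_v+\rho n)\iff\frac1\rho\ge\frac{2(\langle n,b\rangle+h)}{\|w-v\|^2},
\end{equation}
and likewise for equality. Different $w$ give different affine functions of $n$ on the right. In particular, three pairwise space-like sites have at most two \emph{triple points}, meaning points where their functions $k$ agree.

The cell of $v$ is therefore $\{s_v+\rho n:\rho\le R(n)\}$, where $1/R$ is a maximum of finitely many such affine functions. Points with $\rho<R(n)$ lie in no other cell. None of the affine functions is positive on the whole circle, so dual vertices cut the boundary of the cell into at least two arcs. Each arc is shared with exactly one other cell. The two sectors joining the arc to the two sites form a simple quadrilateral, and $q$ has slope one along its sides. These quadrilaterals tile the plane.

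Conversely, given an s-embedding, let $\tilde q=\max(k_{v_0^\bullet},k_{v_1^\bullet})$ on each quad. On a side ending at $v_0^\bullet$, the two functions agree at the dual end, and the first grows at unit speed. So $\tilde q=k_{v_0^\bullet}$ on that side. Thus $\tilde q$ is a well-defined $1$-Lipschitz extension of $\cQ$ to $\C$. It follows that $\tilde q\ge k_v$ for all primal $v$, and so $\tilde q=q$.

Since $\ell_e^\bullet>0$, we have $q=k_v$ near $s_v$. If $v$ were hidden by $w$, then $q$ would increase along the segment from $s_v$ to $s_w$, so all primal vertices are visible. Each quad is covered by the cells of its two primal vertices, so no other cell meets its interior. The points in three or more cells are therefore exactly the dual vertices, and the cells containing a dual vertex are those of its neighbours.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hybrid}]
Let $\cV$ be the set of primal vertices of $\cS$, called \emph{old} sites. Above each point of $K$ we place a \emph{new} site $w$, with
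\[
t_w\in[\vartheta(s_w)+5\delta,\ \vartheta(s_w)+6\delta].
\]
Let $\cS_A$ be the diagram of $\cV$ together with the new sites above $A$. Define $\cS_A'$ in the same way, with the same new sites. A new site hides every old site, of either embedding, within distance $\delta$. Lemma \ref{lem:voronoi} now gives (1)--(3) and the bound on $\cQ$. It remains to choose the heights so that the inradii are large enough.

Let $\lambda=\tau^7$ and choose the heights one at a time. When choosing $t_w$, call a site \emph{earlier} if it is old or already chosen, and lies within distance $1$ of $s_w$. We require that
\begin{itemize}
\item[(i)] $\big||s_w-s_v|-|t_w-t_v|\big|\ge\lambda$ for each earlier site $v$;
\item[(ii)] $|k_w(z)-k_v(z)|\ge\lambda$ for each triple point $z$ of pairwise space-like earlier sites $v,v',v''$.
\end{itemize}
There are $O(\tau^{-2})$ earlier sites, so the excluded heights have measure $O(\lambda\tau^{-6})\ll\delta$. We can thus meet the requirements for $\cS$ and $\cS'$ simultaneously.

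Any two visible sites of $\cS_A$ are at Minkowski distance at least $\lambda$. If one of them is new, this follows from (i). For old sites, \eqref{eq:inradius} and \eqref{eq:polar} show that the cell of $v$ in $\cS$ contains $B(s_v,\tau^2)$. This gives $|s_v-s_{v'}|-|t_v-t_{v'}|\ge\tau^2$ for any two old sites.

Next we make an observation about triple points. Suppose that visible sites $v_1,v_2,v_3$ lie within $O(\delta)$ of $z$, and that the values $k_{v_i}(z)$ differ by at most $2\lambda^9$. Writing $s_{v_i}-z=\rho_in_i$ with $|n_i|=1$, we have
\[
\lambda^2\le\|v_i-v_j\|^2=\rho_i\rho_j|n_i-n_j|^2+O(\lambda^9).
\]
Hence $\rho_i\ge c\lambda^2$ and $|n_i-n_j|\ge c\lambda$. The Jacobian of $(k_{v_1}-k_{v_2},k_{v_1}-k_{v_3})$ at $z$ has modulus $\frac12\prod_{i<j}|n_i-n_j|\ge c\lambda^3$. On $B(z,c\lambda^2)$, this map has first derivatives $O(1)$ and second derivatives $O(\lambda^{-2})$. By the inverse function theorem, there is a triple point within $C\lambda^6$ of $z$, and it is the only one in $B(z,c\lambda^5)$.

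Now take a quad of $\cS_A$ which is not a quad of $\cS$, with sites $v_0,v_1$ and dual vertices at $z_0,z_1$. We claim that $|z_0-z_1|\ge\lambda^9$. For $j=0,1$, pick a third site $w_j$ whose cell contains $z_j$. If $w_0=w_1$, the claim follows from the uniqueness just observed.

If $w_0\ne w_1$, one of the four sites is new. Indeed, by (i), a hidden site has $k<q$ everywhere. So if all four were old, the arc from $z_0$ to $z_1$ would be an arc of the diagram of $\cV$, and the quad would belong to $\cS$. Let $w$ be the last chosen of the four. If $|z_0-z_1|<\lambda^9$, the four functions $k$ differ by at most $2\lambda^9$ at $z_0$. The other three sites then have a triple point within $C\lambda^6$ of $z_0$, where (ii) fails. This proves the claim.

Write $z_j=s_{v_0}+\rho_jn_j$. The equality case of \eqref{eq:polar} gives $\rho_j\ge c\lambda^2$ and $|z_0-z_1|\le C\lambda^{-2}|n_0-n_1|$. Therefore
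\[
\ell_e^\circ=\sqrt{\rho_0\rho_1}\,|n_0-n_1|\ge c\lambda^{13}.
\]
Since also $\ell_e^\bullet\ge\lambda$, \eqref{eq:inradius} gives $r_e\ge\lambda^{14}\ge\tau^{100}$.

For the last assertion, run the same construction with no old sites, $K=\delta\Z^2$, and $\delta^2$ in place of $\tau$.
\end{proof}

\subsection{Analysis of the discrete fermions}\label{subsec:fermions}
Consider first an abstract quadrangulation of the sphere or of a disc, with weights $\theta_e\in(0,\frac\pi2)$. Given the orientation of the loops, each quad has two opposite \emph{incoming} sides and two \emph{outgoing} ones. For an incoming side $c$ and an outgoing side $c'$ of $e$, let $U(c',c)=\pm\sin\theta_e$ if they share a primal vertex, and $U(c',c)=\pm\cos\theta_e$ if they share a dual one.

The signs are chosen so that their product is $-1$ in each quad and around each inner vertex. This is Kasteleyn's condition for the matrix $1-U$. Such signs exist, and are unique up to changing the signs of the row and column of some sides. On the sphere, the bosonisation identity \cite{dubedat,boutillier-detiliere} states that the loop partition function satisfies
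\begin{equation}\label{eq:determinant}
Z^2=|\det(1-U)|\prod_e\frac{1+x_e^2}{2}.
\end{equation}

A \emph{solution} is a real function $X$ on sides such that, in each quad, $U$ maps its incoming values to its outgoing values. This is the propagation equation of \cite{chelkak}. The $2\times2$ blocks of $U$ are orthogonal, so on a disc we may define Smirnov's function $H$ by
\[
H(v^\bullet)-H(v^\circ)=X((v^\bullet v^\circ))^2 .
\]
The following is a case of \cite[Proposition 2.11]{chelkak}. We recall the proof to stress that it needs no embedding.

\begin{lemma}\label{lem:max}
On a disc, $H$ attains its maximum and its minimum on the boundary.
\end{lemma}

\begin{proof}
Suppose that the maximum is attained at an inner primal vertex $v$. In a quad at $v$, let $c,c'$ be the incoming and outgoing sides at $v$, and let $c''$ be the other incoming side. Maximality gives $|X(c'')|\le|X(c')|$, and hence
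\[
U(c',c)X(c)X(c')\ge(1-\cos\theta_e)X(c')^2 .
\]
If $X$ were nonzero on some side at $v$, it would be nonzero on all of them, and the product of the signs around $v$ would be $+1$. So $X$ vanishes on these sides, and the neighbours of $v$ attain the maximum too. The same conclusion is immediate for a dual vertex, so the maximum propagates to the boundary. The minimum is symmetric.
\end{proof}

On an s-embedding we may take the signs for which $\cX=U\cX$. Solutions are then exactly the functions satisfying
\[
X(c)=\Re(F(e)\cX(c))\quad\text{for each side $c$ of each quad $e$},
\]
for some complex \emph{s-holomorphic} function $F$ \cite[Proposition 2.5]{chelkak}; we drop a constant phase from the convention there. We view $F$ as a function on the plane, constant on each quad.

Let the embedding be admissible, and let $q$ be as in Section \ref{subsec:geometry}. Along a side $c$, parametrised by $s\in[0,1]$, we have $dz=\cX(c)^2ds$ and $dq=|\cX(c)|^2ds$. So the forms
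\begin{equation}\label{eq:forms}
dI=F\,dz+\bar F\,dq,\qquad dH=\tfrac12\left(\Re(F^2dz)+|F|^2dq\right)
\end{equation}
restrict to $2X(c)\cX(c)\,ds$ and $X(c)^2ds$ from both adjacent quads. They therefore define a Lipschitz function $I$, and a Lipschitz extension of $H$ with $|\nabla H|\le|F|^2$.

An admissible embedding satisfies $\operatorname{Lip}(\frac{1+\kappa}2,C\delta)$. This is the only hypothesis of the following result, which rests on \cite[Section 6]{clr}.

\begin{proposition}[{\cite[(2.23), Theorem 2.17]{chelkak}}]\label{prop:regularity}
There is $\beta=\beta(\kappa)>0$ such that, if $F$ is s-holomorphic in $B(z,R)$ and $C\delta\le\rho\le R$, then
\begin{equation}\label{eq:holder}
\osc_{B(z,\rho)}F\le C(\rho/R)^\beta\sup_{B(z,R)}|F|.
\end{equation}
Moreover, either
\begin{equation}\label{eq:F-via-H}
\sup_{B(z,R/2)}|F|^2\le CR^{-1}\osc_{B(z,R)}H,
\end{equation}
or $\sup_{B(z,3R/4)}|F|^2\ge ce^{cR/\delta}R^{-1}\osc_{B(z,R)}H$.
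\end{proposition}

Solving for $F(e)$ from the values of $X$ on two opposite sides, and using $\Delta_e\ge2r_e$, we get $|F(e)|^2\le\tau^{-200}\osc_eH$. Hence \eqref{eq:F-via-H} holds for all $R\ge\delta^{1/4}$.

\subsection{Proof of Proposition \ref{prop:partition}}\label{subsec:partition}
Translate and rescale so that $B(u,r)$ becomes the unit disc. The mesh becomes $\hat\delta=\delta/r\le\delta^{3/4}$. Write $B_s=B(0,s)$ and $\|X\|_s=\sup_{B_s}|F|$. Let $\mathcal E,\mathcal E'$ be the spaces of solutions in $D$ on the two embeddings, using the same roots $\cX$ on common sides. We take $C_1=240L$, where the constant $L\ge6$ is fixed in Step 3.

Apply Lemma \ref{lem:max} inside a cycle close to $\partial B_{5s/2}$, and then \eqref{eq:F-via-H}. For $1\le s\le C_1/3$ and $X$ in either space, this gives
\begin{equation}\label{eq:weak-max}
\|X\|_s\le C\sup_{2s\le|z|\le3s}|F|.
\end{equation}

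\subsubsection*{Step 1. Reduction to a determinant}
An \emph{exterior} is a weighted quadrangulated disc, glued to $D$ along $\partial D$ to form a sphere. Any non-crossing pairing is induced by a configuration on some exterior. Letting the weights $x_e$ tend to $0$ on its open edges and to $1$ on its closed ones, we recover $Z_D(\xi)$ and $Z_D'(\xi)$ up to a common factor. It is thus enough to prove the estimate uniformly over exteriors $\xi,\zeta$, for the partition functions $Z_\xi,Z'_\xi$ on the sphere. We extend the signs in $D$ to the exterior. The same extension works for both embeddings, since they agree near $\partial D$.

Half of the sides on $\partial D$ are incoming for $D$. If a solution in $D$ vanishes on these, then it vanishes on the outgoing ones by orthogonality, and hence everywhere by Lemma \ref{lem:max}. So the incoming values are coordinates on $\mathcal E$, and the outgoing values are obtained from them by a matrix $U_D$. Define $U_D'$ and, for the exterior, $U_\xi$ in the same way. Taking Schur complements in \eqref{eq:determinant} gives
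\[
Z_\xi^2=c_Dc_\xi|\det(1-U_\xi U_D)|,\qquad (Z'_\xi)^2=c_D'c_\xi|\det(1-U_\xi U'_D)|,
\]
where $c_D,c_D'$ do not depend on $\xi$. In particular, the determinants are nonzero. In the incoming coordinates, define
\[
T_\xi=(1-U_\xi U_D')^{-1}(1-U_\xi U_D):\ \mathcal E\to\mathcal E'.
\]
The relation $X'=T_\xi X$ says exactly that the boundary values of $X'-X$ extend to a solution in the exterior $\xi$. Moreover,
\begin{equation}\label{eq:cross-ratio}
\left(\frac{Z'_\xi Z_\zeta}{Z_\xi Z'_\zeta}\right)^2=|\det(1+N)|,\qquad N=T_\xi^{-1}T_\zeta-1 .
\end{equation}

\subsubsection*{Step 2. A maximum principle across the two lattices}
There is $\alpha=\alpha(\kappa)>0$ such that, for all $X\in\mathcal E$ and $X'\in\mathcal E'$,
\begin{equation}\label{eq:two-lattices}
\sup_{B_L}|F'-F|\le\sup_{\partial B_L}|F'-F|+C_L\delta^\alpha(\|X\|_{4L}+\|X'\|_{4L}).
\end{equation}

\begin{proof}
Constants here may depend on $L$. Normalise $\|X\|_{4L}\le1$, and let the subscript $\rho$ denote mollification at scale $\rho=\hat\delta^{1/2}$. We use \eqref{eq:forms}, \eqref{eq:holder}, $|\nabla q|\le1$ and $q=\vartheta+O(\hat\delta)$. On $B_{3L}$, these give
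\[
dI_\rho=F\,dz+\bar F\,d\vartheta_\rho+O(\varepsilon),\qquad\varepsilon=\rho^\beta+\hat\delta/\rho .
\]
Since $|\partial\vartheta_\rho|\le\kappa/2$, there is at each point a real-linear map $\mu$, of norm at most $\kappa/(2-\kappa)<1$, defined by
\[
\mu(f+\bar f\,\partial\vartheta_\rho)=\bar f\,\bar\partial\vartheta_\rho\qquad(f\in\C).
\]
The function $g=(\bar\partial I_\rho-\mu(\partial I_\rho))\mathbf 1_{B_{3L}}$ is $O(\varepsilon)$. The Beurling transform is an isometry of $L^2(\C)$, so a Neumann series gives a solution of $\bar\partial J-\mu(\partial J)=g$ with $\|\nabla J\|_{L^2}\le C\varepsilon$.

In $B_{3L}$, the function $I_\rho-J$ solves a homogeneous elliptic system with smooth coefficients. Hence $d(I_\rho-J)=f\,dz+\bar f\,d\vartheta_\rho$ for a smooth $f$ with $\|f-F\|_{L^2(B_{3L})}\le C\varepsilon$. Closedness of this form reads
\begin{equation}\label{eq:beltrami}
\bar\partial f=\overline{\bar\partial f}\,\bar\partial\vartheta_\rho-\overline{\partial f}\,\partial\vartheta_\rho .
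\end{equation}
Solutions of \eqref{eq:beltrami} satisfy $|\bar\partial f|\le\frac\kappa{2-\kappa}|\partial f|$, so they are quasiregular. They therefore obey the maximum modulus principle, and interior H\"older bounds in terms of their $L^2$ norm, with constants depending only on $\kappa$ and the discs \cite{aim}.

Averaging over discs of radius $\varepsilon^{1/2}$, and using the H\"older bounds for $f$ and $F$, we get $|f-F|\le C\delta^\alpha$ on $\overline{B_L}$. Construct $f'$ from $X'$ in the same way. Equation \eqref{eq:beltrami} is real-linear and is the same for both embeddings. So the maximum modulus principle applies to $f'-f$, which gives \eqref{eq:two-lattices}.
\end{proof}

\subsubsection*{Step 3. The correction is small for every exterior}
If $X'=T_\xi X$, then
\begin{equation}\label{eq:small}
\sup_{6\le|z|\le120L}|F'-F|\le C\delta^\alpha\|X\|_{12L}.
\end{equation}
The same holds with the two embeddings exchanged.

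\begin{proof}
Outside a discrete domain close to $B_1$, the difference $Y=X'-X$ is a solution, and it extends to the exterior. This region is a topological disc, so $H_Y$ is defined on it. Put $m=\sup_{2\le|z|\le3}|F'-F|$. On a cycle close to $\partial B_{5/2}$, the oscillation of $H_Y$ is at most $Cm^2$. By Lemma \ref{lem:max}, the same bound holds on everything outside this cycle. Applying \eqref{eq:F-via-H} in $B(z,|z|/2)$, we get
\begin{equation}\label{eq:decay}
|F'(z)-F(z)|\le Cm|z|^{-1/2}\qquad(6\le|z|\le120L),
\end{equation}
with $C$ independent of $L$. By \eqref{eq:weak-max}, it follows that $\|X'\|_{4L}\le C(\|X\|_{12L}+m)$. Now \eqref{eq:two-lattices} gives
\[
m\le CL^{-1/2}m+C_L\delta^\alpha(\|X\|_{12L}+m).
\]
Fix $L$ so that $CL^{-1/2}\le\frac12$. For small $\delta$ we obtain $m\le C\delta^\alpha\|X\|_{12L}$, and \eqref{eq:decay} gives the claim.
\end{proof}

By \eqref{eq:small} and \eqref{eq:weak-max}, $\|T_\zeta X\|_{12L}\le C\|X\|_{36L}$. Apply \eqref{eq:small} to $T_\zeta$ and to $T_\xi^{-1}$, and then \eqref{eq:weak-max} to $NX\in\mathcal E$. This yields
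\begin{equation}\label{eq:smoothing}
\|NX\|_{40L}\le C\delta^\alpha\|X\|_{36L}.
\end{equation}

\subsubsection*{Step 4. Summing the eigenvalues}
If $\|X\|_{40L}=0$, then $m=0$ in both applications of Step 3. The two corrections then have constant $H_Y$ and vanish on $\partial D$, so $NX=0$. We may thus compute $\det(1+N)$ on the quotient of $\mathcal E$ by such $X$, normed by $\|\cdot\|_{40L}$. Its dimension is at most twice the number of quads meeting $B_{40L}$, which is $O(\tau^{-200})$.

Recall the Gelfand numbers $g_k(N)=\inf\{\|N|_V\|:\operatorname{codim}V<k\}$. Weyl's inequality in Banach spaces \cite[Section 2.a]{konig} states that the eigenvalues of $N$, counted with multiplicity, satisfy $\sum_k|\lambda_k|\le C\sum_kg_k(N)$, with an absolute constant.

Let $C\hat\delta\le h\le1$. Requiring $F$ to vanish on an $h$-net of $B_{40L}$ defines a subspace of codimension $O(h^{-2})$. On this subspace, \eqref{eq:holder} gives $\|X\|_s\le\frac12\|X\|_{s+Ch}$ whenever $s+Ch\le40L$. Iterating, $\|X\|_{36L}\le Ce^{-c/h}\|X\|_{40L}$. Together with \eqref{eq:smoothing}, this shows that
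\[
g_k(N)\le C\delta^\alpha\exp\big(-c\min(\sqrt k,\delta^{-3/4})\big).
\]
Therefore
\[
\sum_k|\lambda_k|\le C\delta^\alpha\big(1+\tau^{-200}e^{-c\delta^{-3/4}}\big)\le C\delta^\alpha .
\]
So $\det(1+N)=1+O(\delta^\alpha)$, and \eqref{eq:cross-ratio} completes the proof.\qed

\section{Convergence of the Loop Ensemble}

\subsection{Crossing estimates and six-arm points}\label{subsec:arms}
We use the FKG inequality, the Markov property and comparison of boundary conditions freely \cite{grimmett}. The remaining input is the following case of \cite[Theorem 1.2]{mahfouf}. Suppose that $\operatorname{Lip}(\kappa',\delta')$ holds with $\kappa'<1$, and that all inradii are at least $\delta'e^{-\rho/\delta'}$, where $\rho\ge\delta'$. Then a square annulus of radii $\ell$ and $3\ell$, where $\ell\ge C(\kappa')\rho$, contains a surrounding open circuit with probability at least $p(\kappa')>0$ under free boundary conditions. The same holds for the dual model.

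On an admissible embedding we may take $\delta'=C\delta$ and $\rho=\delta^{1/3}$. Hence, for $s\ge\delta^{1/4}$,
\begin{equation}\label{eq:rsw}
\P\big[\text{an open circuit in $B(z,5s)\setminus B(z,s)$ surrounds $z$}\ \big|\ \text{edges outside this annulus}\big]\ge p,
\end{equation}
and likewise for dual-open circuits. There are two standard consequences for $\delta^{1/4}\le s\le s'$. An open path, a dual-open path or a loop crosses $B(z,s')\setminus B(z,s)$ with probability at most $C(s/s')^c$. Changing the model outside $B(z,s')$ changes the law in $B(z,s)$ by at most $C(s/s')^c$ in total variation. In particular, the infinite-volume measure is unique, and its loops are finite.

\begin{lemma}\label{lem:six}
On an admissible embedding, take a measure around a discrete domain containing $B(u,20\eta)$. Let $\delta^{1/4}\le r\le\eta/100$, and let $Y\subset B(u,2\eta)$ be a $100r$-separated set. Let $\mathcal A_y$ be the event that six paths, alternately open and dual-open, cross $B(u,17\eta)\setminus B(y,r)$. Then
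\[
\sum_{y\in Y}\P[\mathcal A_y]\le C(r/\eta)^c .
\]
\end{lemma}

\begin{proof}
Choose a discrete domain $O$ between $B(u,15\eta)$ and $B(u,16\eta)$. Consider the dual clusters of the configuration restricted to $O$, viewed as compact subsets of the plane. Let $\mathcal D$ be the family of those which meet both $\partial O$ and $B(u,3\eta)$. Let $\mathcal T_y$ be the event that $B^y=\overline{B(y,6r)}$ meets three members of $\mathcal D$.

\emph{Step 1: $\P[\mathcal T_y]\ge p\,\P[\mathcal A_y]$.} Choose a discrete domain $O_y$ between $B(y,5r)$ and $B^y$, and condition on the edges outside it. This determines which vertices of $\partial O$ are endpoints of dual-open crossings of $O\setminus O_y$. Let $\mathcal I$ be the event that three such vertices alternate on $\partial O$ with three primal vertices, each joined to $B(y,r)$ by an open path in $O$. Then $\mathcal A_y\subset\mathcal I$, and $\mathcal I$ is increasing in the edges of $O_y$.

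By FKG and \eqref{eq:rsw}, given $\mathcal I$, an open circuit in $O_y$ surrounds $B(y,r)$ with probability at least $p$. In that case the three primal vertices are connected in $O$. The three dual crossings then belong to distinct members of $\mathcal D$, and $\mathcal T_y$ occurs.

\emph{Step 2: conditioning on dual clusters.} Condition on some given sets being dual clusters in $O$. The remaining dual edges have free boundary conditions along these clusters, and some wiring on $\partial O$. So they are stochastically dominated by the dual configuration of the free measure on $O$. Revealing the clusters of boundary vertices one at a time and using \eqref{eq:rsw}, we obtain $\P[|\mathcal D|\ge k]\le(1-p)^k$. In particular, $\E|\mathcal D|^2\le C$.

\emph{Step 3: bridges.} Fix two disjoint possible clusters $\td_1,\td_2$. A \emph{bridge at $y$} is a simple path in $B^y$ from $\td_1$ to $\td_2$, whose interior avoids both. Let $\mathcal B_y$ be the event that a dual-open path in $O$, starting on $\partial O$ and avoiding $\td_1\cup\td_2$, meets a bridge at $y$. We claim that
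\begin{equation}\label{eq:bridges}
\sum_{y\in Y}\P[\mathcal B_y\mid\td_1,\td_2\in\mathcal D]\le C(r/\eta)^c.
\end{equation}

Both clusters touch $\partial O$. Hence exactly one component $G$ of $\operatorname{int}O\setminus(\td_1\cup\td_2)$ is adjacent to both. It is simply connected, and its boundary consists of a part along $\td_1$, a part along $\td_2$, and two arcs of $\partial O$. Bridges are crosscuts of $G$ separating these two arcs. After its last visit to $\partial O$, the path in $\mathcal B_y$ runs in $G$ from one of the arcs. We fix this arc $g$, at the cost of a factor $2$.

Consider only those $y$ at which there is a bridge. Let $Y(y)\ni y$ be the set of $y'$ such that every path in $G$ from $g$ to a bridge at $y$ meets $B^{y'}$. For any $y\ne y'$, we have $y'\in Y(y)$ or $y\in Y(y')$. Otherwise there would be a bridge at $y$ reachable from $g$ while avoiding $B^{y'}$, and a bridge at $y'$ reachable while avoiding $B^y$. But these bridges are disjoint, so one of them separates the other from $g$.

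If $n$ points satisfy $|Y(y)|\le k$, counting pairs gives $n(n+1)/2\le nk$, so $n\le2k$. The annuli $B(y',30r)\setminus B^{y'}$ are disjoint, and a path from $g$ to a bridge at $y$ crosses $|Y(y)|$ of them. It also joins $B^y$ to $\partial O$. By Step 2 and \eqref{eq:rsw}, the conditional probability of such a dual-open path is at most
\[
\min\{C(r/\eta)^c,\ (1-p)^{|Y(y)|}\}\le C(r/\eta)^{c/2}(1-p)^{|Y(y)|/2}.
\]
Since $\sum_k2k(1-p)^{k/2}<\infty$, this proves \eqref{eq:bridges}.

\emph{Step 4: summation.} On $\mathcal T_y$, take a simple polygonal path in $B^y$ which visits three members of $\mathcal D$. List its visits to these three in order, deleting consecutive repetitions. All three appear, so some three consecutive entries $\td_1,\td_3,\td_2$ are distinct. The corresponding piece of the path is a bridge from $\td_1$ to $\td_2$ which meets $\td_3$. Thus $\mathcal B_y$ occurs for the pair $(\td_1,\td_2)$. Multiplying \eqref{eq:bridges} by $\P[\td_1,\td_2\in\mathcal D]$ and summing over pairs, we get
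\[
\sum_y\P[\mathcal T_y]\le C(r/\eta)^c\,\E|\mathcal D|^2 .
\]
Steps 1 and 2 finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:replacement}}
Let $a=\min(1,\alpha)/8$ and $r=\delta^{2a}$. Split $A'\setminus A$ into $O(r^{-2})$ \emph{boxes} using a square grid of side $r$. For a family $\mathsf B$ of boxes, let $\P_{\mathsf B}$ be our measure on the embedding indexed by $A\cup\bigcup\mathsf B$. Fix an event $E$ determined by $\pi_D$ and the configuration outside $D$, and put $f(\mathsf B)=\P_{\mathsf B}[E]$.

\subsubsection*{Step 1. One box}
Let $b$ be a box with centre $y$, and let $\mathcal A_b$ be the event of Lemma \ref{lem:six} at $y$, with inner radius $2C_1r$. Then
\begin{equation}\label{eq:one-box}
|f(\mathsf B\cup\{b\})-f(\mathsf B\setminus\{b\})|\le C\delta^\alpha+\P_{\mathsf B}[\mathcal A_b].
\end{equation}

\begin{proof}
The two embeddings differ only inside $B(y,r)$. Take a discrete domain $D_b$ between $B(y,C_1r)$ and $B(y,2C_1r)$. A configuration $\omega$ outside $D_b$ induces a pairing $\xi(\omega)$ on $\partial D_b$. Its probability is proportional to $Z_{D_b}(\xi(\omega))$ times a weight that is the same for both embeddings. By Proposition \ref{prop:partition}, the two laws of $\omega$ are within $C\delta^\alpha$ in total variation.

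Fix $\omega$, and let $2k$ be the number of its arcs in $D\setminus D_b$ which join $\partial D_b$ to $\partial D$. If $k\le1$, then $\omega$ determines $\pi_D$. If $k\ge3$, the open and dual-open paths running along these arcs show that $\mathcal A_b$ occurs.

Suppose that $k=2$. The four arcs are connected on their inner side in one of two non-crossing ways, and $\pi_D$ is determined by $\omega$ and this choice. Let $z_1,z_2$ be the total weights of the configurations in $D_b$ giving each way, omitting the factors $\sqrt2$ of loops that use the four arcs. Joining the outer ends of the four arcs in the first or second way, and keeping the arcs which return to $\partial D_b$, gives non-crossing pairings $\xi_1,\xi_2$ on $\partial D_b$. We have
\[
Z_{D_b}(\xi_1)=2z_1+\sqrt2z_2,\qquad Z_{D_b}(\xi_2)=\sqrt2z_1+2z_2 .
\]
One of these pairings, say $\xi_1$, is $\xi(\omega)$. The conditional probability of the first connection is then
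\[
\frac{2z_1}{Z_{D_b}(\xi_1)}=2-\sqrt2\,\frac{Z_{D_b}(\xi_2)}{Z_{D_b}(\xi_1)}.
\]
The last ratio is at most $\sqrt2$, so by Proposition \ref{prop:partition} it changes by $O(\delta^\alpha)$ between the embeddings. Since $\P_{\mathsf B}$ is one of the two measures compared, \eqref{eq:one-box} follows.
\end{proof}

\subsubsection*{Step 2. All boxes}
Lemma \ref{lem:six} bounds a sum under a single measure, so we replace the boxes in a random order. Let $\mathsf B_t$ contain each box independently with probability $t$. By Russo's formula and \eqref{eq:one-box},
\[
\Big|\frac{d}{dt}\E f(\mathsf B_t)\Big|\le\sum_b\E|f(\mathsf B_t\cup\{b\})-f(\mathsf B_t\setminus\{b\})|\le Cr^{-2}\delta^\alpha+\E\sum_b\P_{\mathsf B_t}[\mathcal A_b].
\]
The centres of the boxes split into boundedly many $200C_1r$-separated sets, so the last sum is at most $C(r/\eta)^c$. The derivative is therefore $O(\delta^{\alpha/2}+\delta^{ac})$. Integrating over $t\in[0,1]$ proves the theorem.\qed

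\subsection{Proof of Theorem \ref{thm:main} and its corollaries}\label{subsec:main-proof}
Put $\sigma=\min(a,a'/9)$, $\eta=\delta^\sigma$ and $R=1/\eta$. Let $\cS,\cS'$ be $\delta$-approximations of $\vartheta,\vartheta'$, where $|\vartheta-\vartheta'|\le\delta$ on $B(0,1/\delta)$. We claim that, for some $\gamma\in(0,\sigma)$ depending only on $\kappa$,
\begin{equation}\label{eq:cauchy}
d(\P_\cS,\P_{\cS'})\le C\delta^\gamma .
\end{equation}

First we localise. Consider two measures, in finite or infinite volume, on admissible embeddings which agree in $B(0,R^3/2)$. By Section \ref{subsec:arms} they can be coupled so that, with probability $1-O(R^{-c})$, the configurations agree in $B(0,R^2)$ and no loop joins $B(0,R)$ to $\partial B(0,R^2/2)$. Loops avoiding $B(0,R)$ have spherical diameter $O(1/R)$. So the laws of the two loop ensembles are within $CR^{-c}$.

Apply Proposition \ref{prop:hybrid} with $K=\delta\Z^2\cap B(0,R^3)$. The preceding paragraph compares $\cS_K$ with $\cS_K'$. By symmetry, it remains to compare $\cS$ with $\cS_K$, and we may do so under the free measure on a discrete domain containing $B(0,2R^3)$.

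Cover $K$ by $O(\eta^{-8})$ grid squares of side $\eta$. Divide them into $50^2$ classes, so that centres in one class are $50\eta$-separated. We add the points of $K$ one class at a time. For the centres $u_j$ in the current class, choose discrete domains $D_j$ between $B(u_j,20\eta)$ and $B(u_j,21\eta)$. These are disjoint.

Apply Theorem \ref{thm:replacement} to each $D_j$ in turn. The joint law of all the $\pi_{D_j}$ and the configuration outside $\bigcup_jD_j$ changes by at most $C\eta^{-8}\delta^{a'}\le C\eta$ in total variation. When these data agree, the loops not contained in a single $D_j$ are in bijection. Corresponding loops differ only by arcs inside the $D_j$ with the same endpoints, so they are within $C\eta$ of each other. All other loops are within $C\eta$ of constant curves. Each class thus costs $C\eta$ in the distance $d$, and \eqref{eq:cauchy} follows.

By the last part of Proposition \ref{prop:hybrid}, for large $k$ there is an embedding $\cS^{(k)}$ which is a $\delta$-approximation of $\vartheta$ for every $\delta\in[2^{-k},2^{1-k}]$. By \eqref{eq:cauchy}, consecutive laws $\P_{\cS^{(k)}}$ are within $C2^{-\gamma k}$. They therefore converge to a law $\P_\vartheta$, at the same rate. One more application of \eqref{eq:cauchy} gives (1). Applying (1) and \eqref{eq:cauchy} to $\delta$-approximations of $\vartheta$ and $\vartheta'$ gives (2).\qed

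\begin{proof}[Proof of Corollary \ref{cor:no-rate}]
The function $\vartheta^\delta(z)=\inf_v(\cQ^\delta(v)+\kappa|z-\cS^\delta(v)|)$ is $\kappa$-Lipschitz. Since $\cQ^\delta$ is $1$-Lipschitz and satisfies $\operatorname{Lip}(\kappa,\delta)$, the embedding $\cS^\delta$ is a $\delta$-approximation of $\vartheta^\delta$. Also $\vartheta^\delta\to\vartheta$ locally uniformly. Apply both parts of Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:layered}]
Place the primal vertex $(x,y)\in\delta\Z^2$ at
\[
\Big(x,\ \int_0^y\cosh\varphi^\delta,\ \int_0^y\sinh\varphi^\delta\Big)\in\R^{2,1}.
\]
Each face between rows $k$ and $k+1$ becomes a Minkowski square of side $\delta$. Place its dual vertex at its centre minus $\frac\delta{\sqrt2}(0,\sinh\varphi_k,\cosh\varphi_k)$. This point is light-like separated from the four corners.

Vertical edges have $\ell^\bullet=\ell^\circ=\delta$. Relative to the midpoint of a horizontal edge in row $k$, the two dual vertices are at $\frac\delta2(0,\sinh s,-\cosh s)$, with $s=2J_c-\varphi_k$ above and $s=-2J_c-\varphi_{k-1}$ below. These parameters differ by $4J_k>0$. So the dual vertices in each column are correctly ordered, and the quads tile the plane. For this edge $\ell^\circ/\ell^\bullet=\sinh2J_k$. Since $\cot\theta_e=\sinh2J_e$, the weights are the prescribed ones.

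This embedding is an $O(\delta)$-approximation of the $(\tanh M)$-Lipschitz surface parametrised by the display, and these surfaces converge locally uniformly. The maps $(x,y)\mapsto(x,\int_0^y\cosh\varphi^\delta)$ are uniformly bi-Lipschitz and converge locally uniformly. They carry the lattice loops to within $O(\delta)$ of the embedded loops. Theorem \ref{thm:main} now gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{thm:domains}}
Fix curves $\Gamma_1,\dots,\Gamma_n$, not necessarily distinct, and put $\Phi=\prod_i\chi(\Gamma_i)$. Constants may now also depend on $n$, on $\Omega$ and on a bound for $|t|$. The functional $\Phi$ is increasing in the configuration, so $\E^t_\cS\Phi$ is non-increasing in $t$. A link pattern determines which primal boundary vertices are connected inside a domain. Hence the replacements of Section \ref{subsec:main-proof} change $\Phi$ by $O(\eta)$ whenever the coupling succeeds.

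We claim that any two $\delta$-approximations of $\vartheta$ satisfy
\begin{equation}\label{eq:sandwich}
\E^t_\cS\Phi\le\E^{t-200\eta}_{\cS'}\Phi+C\eta .
\end{equation}
Take $K$ to be the part of $\delta\Z^2$ in a fixed disc containing $\Omega_{t-2}$. Call a square with centre $u$ \emph{regular at level $s$} if the signed distances at $u$ defining $\Omega_s$ and $\Omega_s^\bullet$ both differ from $s$ by more than $22\eta$. In the domain $D_j$ around such a square, either no edge is fixed, or all edges are open, or all are closed. In the first case Theorem \ref{thm:replacement} applies. In the other two, the replacement changes neither the link pattern nor the law outside $D_j$.

Each square is regular at one or more of the levels $t$, $t-50\eta$, $t-100\eta$. Go through these levels in order. At each one, replace the regular squares not yet treated, class by class. Each class costs $O(\eta)$, and lowering the level only increases $\E\Phi$. This leads from $\cS$ at level $t$ to $\cS_K$ at level $t-100\eta$, where the model coincides with the one on $\cS_K'$. Removing the squares by the same procedure leads to $\cS'$ at level $t-200\eta$. This proves \eqref{eq:sandwich}.

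Let $\psi(t)=\liminf_k\E^t_{\cS^{(k)}}\Phi$, a non-increasing function. Chain \eqref{eq:sandwich} along the sequence $\cS^{(k)}$, in both directions, and sum the geometric series. For every $\delta$-approximation $\cS$, this gives
\[
\psi(t+C\delta^\sigma)-C\delta^\sigma\le\E_\cS^t\Phi\le\psi(t-C\delta^\sigma)+C\delta^\sigma .
\]
Since $\gamma<\sigma$, we get $\E^{t_\delta}_{\cS^\delta}\Phi\to\psi(t+)$ if $t_\delta\ge t+\delta^\gamma$. If $\psi$ is continuous at $t$, the same holds for every $t_\delta\to t$.

Finally, let the $\Gamma_i$ range over a countable dense set of curves. The corresponding functions $\psi$ have countably many discontinuities in total, and these form the exceptional set. The function $\chi$ is $1$-Lipschitz with values in $[0,1]$, so convergence of these joint moments gives convergence of all finite-dimensional distributions.\qed

\end{document}
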